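# Square-root cancellation for Ruelle operators with two parameters, and sharp large deviations on arbitrary basic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petkov and Stoyanov stated spectral estimates for two-parameter Ruelle operators, and large deviation asymptotics in exponentially small windows, under strong geometric assumptions. As stated, these results fail for some observables. We prove such results for almost every observable, in the sense of prevalence, in every class from Hölder to $C^\infty$ and on every hyperbolic basic set. The contraction rate is $\max\{\theta e^{P(f)},e^{P(2f)/2}\}$, and we show that no observable admits a better one. We also deduce that exponential mixing is $C^\infty$-dense among Axiom A flows.

## 1. Introduction

### 1.1 Setting

Let $\varphi_t$ be a $C^2$ flow with generator $X$ on a smooth manifold $M$. Let $\Lambda$ be a hyperbolic basic set that is not a single orbit. A Markov family [B, PP] provides:

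- a mixing two-sided subshift of finite type $(\Sigma,\sigma)$ on $q$ symbols;
- a Hölder map $\pi:\Sigma\to\Lambda$;
- a Hölder return time $\tau>0$, depending only on future coordinates, with $\pi\sigma x=\varphi_{\tau(x)}\pi x$.

The map $(x,t)\mapsto\varphi_t\pi x$ from the suspension onto $\Lambda$ is bounded-to-one, and it identifies equilibrium states of Hölder potentials.

On the one-sided shift $\Sigma^+$, let $\mathcal F_\theta$ be the space with norm $\|h\|_\theta=\|h\|_\infty+|h|_\theta$, where $|h|_\theta=\sup_{k\ge1}\theta^{-k}\operatorname{var}_kh$. The space $\mathcal F_\theta(\Sigma)$ is its two-sided analogue. We write $h^n$ for Birkhoff sums and $P$ for pressure, and put
$$L_\Phi h(x)=\sum_{\sigma y=x}e^{\Phi(y)}h(y),\qquad \|h\|_{\theta,R}=\|h\|_\infty+|h|_\theta/R .$$

For a Hölder map $G:\Lambda\to\mathbb R^d$, let $g(x)=\int_0^{\tau(x)}G(\varphi_t\pi x)\,dt$. Let $g^+$ be the cohomologous one-sided function defined in §2. If $g$ is already one-sided, then $g^+=g$. Set
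$$\phi_{b,w}=-b\tau+w\cdot g^+,\qquad b\in\mathbb R,\ w\in\mathbb R^d .$$
For $d=1$, the operators $L_{f+i\phi_{b,w}}$ are the two-parameter operators of [PS2], with the real parts of the parameters absorbed into $f$.

### 1.2 Previous results

**Two parameters.** Petkov and Stoyanov [PS1, PS2] extended the one-parameter estimates of Dolgopyat [D1] and Stoyanov [S]. They assume Lipschitz holonomies, local non-integrability and regular distortion. Theorem 1 of [PS2] states that, in frequency-weighted Hölder norms,
$$\|L^n_{f+i\phi_{b,w}}\|\le C|b|^{\varepsilon}\rho^ne^{nP(f)}\qquad(|b|\ge b_0,\ |w|\le B|b|),\tag{1}$$
with an unspecified $\rho<1$. Theorem 2 of [PS2] deduces sharp large deviations in windows of size $e^{-\delta n}$, for $G$ constant on stable leaves. The continuous-time version [PS3] uses (1), and poses the removal of the stable-leaf condition as an open problem.

In a 2026 corrigendum [PS4], the authors restrict the range of $w$ and weaken Theorem 2. Our comparison does not depend on the exact form of that correction: §8 shows that both original conclusions fail for an observable satisfying all their hypotheses. Polynomially shrinking windows were obtained by Pollicott and Sharp [PoS] under a Diophantine condition.

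**Rates.** For one-dimensional expanding systems with expansion rate $J$, Faure and Weich [FW] discuss the conjecture that the generic high-frequency spectral radius is $e^{P(2f)/2}$. Under further hypotheses they prove the bound $e^{P(2f)/2+\langle J\rangle/4}$, where $\langle J\rangle>0$ is an average of $J$. Tsujii [T] obtained a generic square-root bound for suspensions of linear expanding circle maps.

**Mixing.** Rapid (superpolynomial) mixing is prevalent [D2], and holds on an open dense set of smooth Axiom A flows [FMT]. Dolgopyat [D3] proved that exponential mixing is generic for Hölder roof functions on a shift. He conjectured that it is $C^r$-open and dense among Axiom A flows. It is known for special classes, including contact Anosov flows [L], non-jointly integrable Anosov flows with $C^1$ stable bundle [BW], and smooth mixing Anosov flows in dimension three [TZ].

### 1.3 New results

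In §3 we define a Borel class of *good* observables. For real $f\in\mathcal F_\theta$, put
$$\varrho(f)=\max\{\theta e^{P(f)},\ e^{P(2f)/2}\}.$$
The equilibrium state of $2f$ has positive entropy. Hence $P(2f)<2P(f)$, and $\varrho(f)<e^{P(f)}$.

**Theorem A.**

(a) *There is a random $H\in C^\infty(M,\mathbb R^d)$, with compactly supported law, such that $G_0+H$ is almost surely good for every Hölder $G_0$. Thus good observables are prevalent in the sense of* [HSY]*, and in particular dense, in $C^\alpha(\Lambda)$ and in $C^r(M)$ for $1\le r\le\infty$.*

(b) *Let $G$ be good, let $\tau,g^+\in\mathcal F_\theta$, and let $\varepsilon>0$ and $K,Q\ge1$. There are $C,w_0$ such that*
$$\|L^n_{f+i\phi_{b,w}}h\|_{\theta,R}\le C|w|^\varepsilon\big(e^\varepsilon\varrho(f)\big)^n\|h\|_\theta,\qquad R=1+|b|+|w|,\tag{2}$$
*for all $n\ge0$, all $h\in\mathcal F_\theta$, all real $f$ with $\|f\|_\theta\le Q$, and all $|w|\ge w_0$, $|b|\le|w|^K$.*

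The frequency region contains, at high frequency, every ray $b=aw$. These are the rays needed for large deviations. Some restriction on $b$ is unavoidable, since $\tau$ may be locally constant.

Estimate (2) implies one of the form (1). In the norm $\|\cdot\|_{\theta,R}$, the operator $L^n$ is bounded by $Ce^{nP(f)}$ and also by $CR^{1+\varepsilon}(e^\varepsilon\varrho(f))^n$. A weighted geometric mean gives $CR^{\varepsilon}\rho^ne^{nP(f)}$ with $\rho<1$.

Taking $d=2$, $b=0$ and $G_1>0$ gives the estimate outside a disc in the *whole* frequency plane, for the time-changed flow $X/G_1$ and the observable $G_2/G_1$.

**Theorem B (optimality).** *Let $f,\psi\in\mathcal F_\theta$ be any real functions and let $\rho>0$. Suppose that for each $\varepsilon>0$ there are $C,w_0$ with*
$$\|L^n_{f+iw\psi}h\|_\infty\le C|w|^\varepsilon(e^\varepsilon\rho)^n\|h\|_\theta$$
*for all $n$, $h$ and $|w|\ge w_0$. Then $\rho\ge\varrho(f)$.*

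For the next theorem, let $d=1$. Let $a$ be an interior point of $\{\int G\,dm: m\text{ an invariant probability on }\Lambda\}$, and put $\psi=g-a\tau$. We consider two cases.

**(i) Discrete time.** Here $T\in\mathbb N$ and $W_T=\psi^T$. The measure $\mathbf P$ is the equilibrium state on $\Sigma$ of a Hölder potential $f$, which we may take one-sided with $L_f1=1$. Put $\beta(t)=P(f+t\psi^+)$.

**(ii) Continuous time.** Here the flow is weak mixing and $W_T=\int_0^TG\circ\varphi_t\,dt-aT$. The measure $\mathbf P$ is the equilibrium state on $\Lambda$ of a Hölder potential $F$. Put $\beta(t)=\Pr(F+tG)-\Pr(F)-ta$, where $\Pr$ is the pressure of the flow.

**Theorem C.** *Let $G$ be good. In either case, for every potential and every such $a$, let $\xi$ minimize $\beta$ and put $\gamma=\beta(\xi)$. Then $c_a=\lim e^{-\gamma T}\int e^{\xi W_T}d\mathbf P$ exists and is positive. Moreover, there is $\delta>0$ such that*
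$$\mathbf P(W_T\in I)\sim\frac{c_a\,e^{\gamma T}}{\sqrt{2\pi\beta''(\xi)T}}\int_Ie^{-\xi y}\,dy\qquad(T\to\infty),$$
*uniformly over intervals $I\subset[-1,1]$ of length at least $e^{-\delta T}$.*

No condition on stable leaves is imposed, so this settles the problem of [PS3] for prevalent $G$.

**Theorem D.** *If $G>0$ is good and $C^2$, the flow of $X/G$ on $\Lambda$ mixes exponentially, for Hölder observables and every Hölder equilibrium state. Consequently, for $2\le r\le\infty$, exponential mixing on all nontrivial basic sets is $C^r$-dense among $C^r$ Axiom A vector fields on a compact manifold.*

This is the density part of Dolgopyat's conjecture. We do not prove openness, nor do we give a test for whether a prescribed $G$ is good.

**Method.** We justify the diagonal approximation (see [FW]) up to a factor $e^{\varepsilon n}$. A smooth random perturbation decorrelates two orbit segments of length $n$ unless each lies in the $n^{-A}$-neighbourhood of the other. Such a neighbourhood contains at most $e^{\varepsilon n}$ itineraries. The use of high moments follows Kahane's treatment of random images [K]. Random roof functions were used by Gossart [G] to study flat traces.

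## 2. Standard facts

We use the following from [PP, Chapters 1–6]. Here $f$ and $\phi$ are real, and constants are uniform for $f$ in a bounded subset of $\mathcal F_\theta$.

**(F1)** $L_f^n1\asymp e^{nP(f)}\asymp\sum_{|v|=n}\sup_{[v]}e^{f^n}$.

**(F2)** $|L_{f+i\phi}^nh|_\theta\le Ce^{nP(f)}\big(\theta^n|h|_\theta+(1+|\phi|_\theta)\|h\|_\infty\big)$.

**(F3)** $L_f$ has a simple leading eigenvalue $e^{P(f)}$ and a spectral gap. For real $c$, the number $e^{P(f)+ic}$ is in the spectrum of $L_{f+i\phi}$ if and only if $e^{i\phi}=e^{ic}\,u\circ\sigma/u$ for some unimodular $u\in\mathcal F_\theta$. For a weak mixing flow this cannot happen with $c=0$ and $\phi=b\tau$, $b\neq0$.

**(F4)** Evaluating $h$ at a fixed point of each cylinder and telescoping gives $h=\sum_{k\ge1}h_k$. Here $h_k$ is linear in $h$, depends on the first $k$ symbols, and satisfies $\|h_k\|_\infty\le\min\{2\|h\|_\infty,\theta^{k-1}\|h\|_\theta\}$.

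We also use Sinai's construction. Fix an admissible past for each symbol. Let $\hat x\in\Sigma$ have the future of $x$ and the past assigned to $x_0$. For Hölder $g$ on $\Sigma$, put
$$u_g(x)=\sum_{j\ge0}\big(g(\sigma^jx)-g(\sigma^j\hat x)\big),\qquad g^+=g-u_g+u_g\circ\sigma .$$
These are bounded linear operations into Hölder spaces of smaller exponent, and $g^+$ is one-sided. Since $u_g(\hat y)=0$, for $y,y'\in\Sigma^+$ with $\sigma^ny=\sigma^ny'$ we have
$$(g^+)^n(y')-(g^+)^n(y)=\sum_{j\ge0}\big(g(\sigma^j\hat y')-g(\sigma^j\hat y)\big).\tag{3}$$

## 3. Almost every observable is good

Embed $M$ smoothly in a Euclidean space and use the Euclidean distance. For $z,z'\in\Lambda$ and $t\ge0$,
$$|\varphi_tz-\varphi_tz'|\le Ce^{Ct}|z-z'|,\qquad |\varphi_tz-z|\le Ct.\tag{4}$$
Call $\ell(z)=\varphi_{[0,1]}z$ a *unit arc*, and write $\tau_+=\max\tau$.

### 3.1 Counting itineraries

**Lemma 1.** *For each $\varepsilon>0$ there is $A$ such that the following holds for all large $n$. If $\Gamma\subset\Lambda$ is covered by $n^2$ unit arcs, then the points $x\in\Sigma$ with*
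$$\operatorname{dist}(\pi\sigma^jx,\Gamma)\le n^{-A}\qquad(0\le j<n)$$
*have at most $e^{\varepsilon n}$ different words $x_0\dots x_{n-1}$.*

*Proof.* The suspension map is bounded-to-one and $\min\tau>0$. Hence $\#\pi^{-1}\ell(z)\le N_1$ for a constant $N_1$. Choose $m$ with $N_1(m\tau_++2)\le e^{\varepsilon m/3}$.

There is $\eta>0$ such that, for every $z\in\Lambda$, the set $\{x:\operatorname{dist}(\pi x,\ell(z))\le\eta\}$ meets at most $N_1$ cylinders $[x_0\dots x_{m-1}]$. Otherwise, letting $\eta\to0$ and using compactness, we would find $N_1+1$ distinct points in some $\pi^{-1}\ell(z)$.

Put $k=\lceil 6\log n/(\varepsilon m)\rceil$. By (4), we can choose $A$ so that, for large $n$, points of $\Lambda$ at distance at most $n^{-A}$ remain $\eta$-close for time $km\tau_+$.

Fix $z$, and suppose $|\pi x-\varphi_tz|\le n^{-A}$ for some $t\in[0,1]$. For $0\le i<k$, the point $\pi\sigma^{im}x$ is within $\eta$ of $\ell(\varphi_{t_i}z)$, where $t_i=\lfloor t+\tau^{im}(x)\rfloor$. There are at most $(m\tau_++2)^k$ possible sequences $(t_i)$, and each allows at most $N_1^k$ words $x_0\dots x_{km-1}$.

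Summing over the $n^2$ arcs, at most $n^2e^{\varepsilon km/3}\le e^{2\varepsilon km/3}$ words of length $km$ can start within $n^{-A}$ of $\Gamma$. Cover $[0,n)$ by $\lceil n/km\rceil$ consecutive blocks of length $km$. The total number of words is at most $e^{2\varepsilon(n+km)/3}\le e^{\varepsilon n}$. ∎

### 3.2 The random perturbation

Let $0\le\Theta\le1$ be smooth, equal to $1$ on the ball of radius $2$, and supported in the ball of radius $3$. Let $Z_l$ be a maximal $2^{-l}$-separated subset of $\Lambda$, and put $\Theta_{l,z}=\Theta(2^l(\cdot-z))$. Define
$$H=\sum_{l\ge1}e^{-l^2}\sum_{z\in Z_l}\omega_{l,z}\Theta_{l,z},$$
where the $\omega_{l,z}\in\mathbb R^d$ are independent with a common $C_c^\infty$ density. Since $\#Z_l\le Ce^{Cl}$, the series converges in every $C^r$, uniformly in $\omega$. So the law of $H$ has compact support in $C^\infty$.

For a Hölder function $B$ on $\Lambda$, let $B^\sharp$ denote the one-sided version of its return integral. Thus $G^\sharp=g^+$.

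**Lemma 2.** *Let $\varepsilon>0$ and $p\in\mathbb N$. For all large $n$, all $x\in\Sigma^+$, all $|w|\ge e^{\varepsilon n}$ and all deterministic $c_y\in\mathbb C$,*
$$\mathbb E\Big|\sum_{\sigma^ny=x}c_y\,e^{iw\cdot(H^\sharp)^n(y)}\Big|^{2p}\le2e^{\varepsilon np}\Big(\sum_y|c_y|^2\Big)^p .$$

*Proof.* For $p$-tuples $\mathbf y,\mathbf y'$ of preimages of $x$, put $c_{\mathbf y}=\prod_ic_{y_i}$ and
$$\Delta(B)=\sum_{i=1}^p\big((B^\sharp)^n(y_i')-(B^\sharp)^n(y_i)\big).$$
The moment equals $\sum_{\mathbf y,\mathbf y'}\overline{c_{\mathbf y}}\,c_{\mathbf y'}\,\mathbb Ee^{iw\cdot\Delta(H)}$.

Let $\Gamma(\mathbf y)$ be the union of the $p$ segments $\{\varphi_t\pi\hat y_i:0\le t\le\tau^{2n}(y_i)\}$. For large $n$ it is covered by $n^2$ unit arcs. Take $A$ from Lemma 1. Write $\mathbf y'\prec\mathbf y$ if all the points $\pi\sigma^j\hat y_i'$, with $i\le p$ and $0\le j<n$, are within $n^{-A}$ of $\Gamma(\mathbf y)$. Call a pair *close* if $\mathbf y'\prec\mathbf y$ and $\mathbf y\prec\mathbf y'$.

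*Close pairs.* Closeness is symmetric, and by Lemma 1 each tuple is close to at most $e^{\varepsilon np}$ tuples. Since $2|c_{\mathbf y}c_{\mathbf y'}|\le|c_{\mathbf y}|^2+|c_{\mathbf y'}|^2$, close pairs contribute at most $e^{\varepsilon np}(\sum|c_y|^2)^p$.

*Other pairs.* By symmetry, suppose that some $z'=\pi\sigma^j\hat y_i'$ with $0\le j<n$ is at distance more than $n^{-A}$ from $\Gamma(\mathbf y)$. Let $l$ be least with $4\cdot2^{-l}\le n^{-A}$, and pick $z\in Z_l$ within $2^{-l}$ of $z'$. The nonnegative function $\Theta_{l,z}$ vanishes on $\Gamma(\mathbf y)$. By (4), it equals $1$ along the orbit of $z'$ for time $c2^{-l}$.

Apply (3) to the return integral of $\Theta_{l,z}$. The terms with index $j<2n$ contribute at least $c2^{-l}$ to $\Delta(\Theta_{l,z})$. For $j\ge2n$, the sequences $\sigma^j\hat y_i$ and $\sigma^j\hat y_i'$ agree in all coordinates $\ge n-j$. Since $\pi$ is Hölder, these terms contribute $O(p2^le^{-c'n})$ in total. As $l=O(\log n)$, for large $n$ we get
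$$\Delta(\Theta_{l,z})\ge c2^{-l-1}.$$

Now integrate over the single variable $\omega_{l,z}$, whose characteristic function decays faster than any power. For each fixed $N$ and all large $n$,
$$|\mathbb Ee^{iw\cdot\Delta(H)}|\le C_N\big(|w|e^{-l^2}2^{-l}\big)^{-N}\le e^{-N\varepsilon n/2}.$$
Also $(\sum|c_y|)^{2p}\le q^{np}(\sum|c_y|^2)^p$. Taking $N\ge2p\varepsilon^{-1}\log q$ bounds the contribution of these pairs by $(\sum|c_y|^2)^p$. ∎

### 3.3 Good observables

Put
$$\Omega_{n,K}=\{(b,w):|b|\le e^{Kn},\ e^{n/K}\le|w|\le e^{Kn}\}.$$
A *pattern set* in $\sigma^{-n}x$ is a subset obtained by prescribing the symbols at some set of positions $S\subset[0,n)$.

**Definition.** A Hölder map $G$ is *good* if, for every $K\in\mathbb N$ and every locally constant $f_0:\Sigma^+\to\mathbb Q$, the following holds for all large $n$. For every $x\in\Sigma^+$, every pattern set $Y\subset\sigma^{-n}x$ and every $(b,w)\in\Omega_{n,K}$,
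$$\Big|\sum_{y\in Y}e^{f_0^n(y)+i\phi_{b,w}^n(y)}\Big|\le e^{n/K}\Big(\sum_{y\in Y}e^{2f_0^n(y)}\Big)^{1/2}.\tag{5}$$

For fixed $K,f_0,n$ this is a closed condition on $G$, so the good set is Borel.

*Proof of Theorem A(a).* Fix $G_0,K,f_0$ and let $G=G_0+H$. First fix also $x,Y,b,w$, and absorb all deterministic phases into the coefficients $c_y$. Apply Lemma 2 with $\varepsilon=1/(2K)$, followed by Markov's inequality. The left side of (5) exceeds half the right side with probability at most $2\cdot4^pe^{-pn/K}$.

Choose an $e^{-Dn}$-net in $\Omega_{n,K}$, and one point $x$ in each cylinder of length $Dn$. The Hölder norm of $g^+$ has a deterministic bound. So, for a large integer $D$ and large $n$, passing to a nearby net point leaves $f_0^n$ unchanged and changes each phase by at most $q^{-n}$. By Cauchy–Schwarz, the sum changes by at most $(\sum_Ye^{2f_0^n})^{1/2}$. It therefore suffices to have the halved bound at net points.

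There are at most $(q+1)^n$ patterns. Hence there are at most $e^{D'n}$ events to consider, with $D'$ independent of $p$. Take $p>KD'$ and apply the Borel–Cantelli lemma. Finally, there are only countably many pairs $(K,f_0)$. ∎

## 4. The spectral estimate and its optimality

The rest of the paper is deterministic. We first pass from the countably many $f_0$ to all potentials.

**Lemma 3.** *Let $G$ be good, $\varepsilon>0$ and $K,Q\ge1$. For all large $n$, all $(b,w)\in\Omega_{n,K}$, all real $f$ with $\|f\|_\theta\le Q$ and all $h$,*
$$\|L^n_{f+i\phi_{b,w}}h\|_\infty\le(e^\varepsilon\varrho(f))^n\|h\|_\theta .$$

*Proof.* Write $\varrho=\varrho(f)$ and $\phi=\phi_{b,w}$. It suffices to prove the bound $Ce^{4\varepsilon n}\varrho^n\|h\|_\theta$. We may assume that $\vartheta:=e^\varepsilon\theta<1$ and that $K\ge1/\varepsilon$ is an integer.

Let $0<\eta\le\min\{\varepsilon,1\}$. By truncating and rounding, choose a rational locally constant $f_0$ with $\|f-f_0\|_\infty\le\eta$ and $\|f_0\|_\theta\le Q+2$. A finite set of functions $f_0$, depending on $Q$ and $\eta$, suffices for all $f$. So (5) holds for all of them once $n$ is large. Let $D\ge1$ be a constant in (F1) valid for every such $f_0$ and $2f_0$. It can be chosen independently of $\eta$.

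Expand $r=e^{f-f_0}-1=\sum_{k\ge1}r_k$ as in (F4). Then $\|r_k\|_\infty\le\min\{4\eta,C_Q\theta^k\}$. By dominated convergence, we can fix $\eta$ so small that
$$D^2\sum_{k\ge1}\vartheta^{-k}\|r_k\|_\infty\le\varepsilon.\tag{6}$$

Set $r_0=1$. Expanding $h$ as well, we obtain
$$L^n_{f+i\phi}h(x)=\sum_{k\ge1}\ \sum_{k_0,\dots,k_{n-1}\ge0}\ \sum_{\sigma^ny=x}e^{f_0^n(y)+i\phi^n(y)}\,h_k(y)\prod_{j<n}r_{k_j}(\sigma^jy).$$
Fix $k,k_0,\dots,k_{n-1}$, and let $J=\#\{j:k_j>0\}$. For fixed $x$, the factor $h_k\prod_j r_{k_j}\circ\sigma^j$ depends only on the symbols of $y$ in
$$S=[0,n)\cap\Big([0,k)\cup\bigcup_j[j,j+k_j)\Big).$$
Apply (5) to each pattern $v$ on $S$. The inner sum has modulus at most
$$\|h_k\|_\infty\prod_j\|r_{k_j}\|_\infty\cdot e^{\varepsilon n}\sum_v\Big(\sum_{y|_S=v}e^{2f_0^n(y)}\Big)^{1/2}.$$

The set $S$ and its complement split $[0,n)$ into at most $2J+2$ intervals. Use (F1) for $f_0$ on the intervals of $S$, and for $2f_0$ on the others. The sum over $v$ is then at most
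$$D^{2J+2}e^{|S|P(f_0)+(n-|S|)P(2f_0)/2}\le D^{2J+2}e^{\eta n}\varrho^n\theta^{-|S|}\le D^{2J+2}e^{2\varepsilon n}\varrho^n\vartheta^{-k-\sum k_j}.$$
Summing over all indices and using (6) gives
$$|L^n_{f+i\phi}h(x)|\le D^2e^{3\varepsilon n}\varrho^n(1+\varepsilon)^n\sum_k\vartheta^{-k}\|h_k\|_\infty\le Ce^{4\varepsilon n}\varrho^n\|h\|_\theta.\qquad∎$$

*Proof of Theorem A(b).* Assume $\varepsilon<1$. Write $L=L_{f+i\phi_{b,w}}$ and $N=\lceil(K+2)\varepsilon^{-1}\log|w|\rceil$. We claim that, for large $|w|$,
$$\|L^jh\|_\infty\le C|w|^\varepsilon(e^\varepsilon\varrho)^j\|h\|_\theta\qquad(0\le j\le N).\tag{7}$$
If $\theta^{-j}\le|w|^\varepsilon$, this follows from (F1) and $e^{P(f)}\le\varrho/\theta$. Otherwise $j\asymp\log|w|$. Then $(b,w)\in\Omega_{j,K'}$ for a fixed $K'$, and Lemma 3 applies.

By (F2), there is a fixed $m$ with
$$|L^mh|_\theta\le(e^\varepsilon\varrho)^m|h|_\theta+CR\|h\|_\infty .$$
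Iterating this inequality and inserting (7) gives
$$\|L^jh\|_{\theta,R}\le C(j+1)|w|^\varepsilon(e^\varepsilon\varrho)^j\|h\|_\theta\qquad(0\le j\le N).\tag{8}$$
Since $R\le3|w|^K$, for large $|w|$ it follows that
$$\|L^Nh\|_\theta\le|w|^{K+2}(e^\varepsilon\varrho)^N\|h\|_\theta\le(e^{2\varepsilon}\varrho)^N\|h\|_\theta .$$
Write $n=kN+j$ with $0\le j<N$, and apply (8) to $L^{kN}h$. This proves (2) with $2\varepsilon$ in place of $\varepsilon$. ∎

*Proof of Theorem B.* Fix $x$ and take $w=w_0$. For each $y\in\sigma^{-n}x$, let $h$ equal $e^{-iw\psi^n(y)}$ on the $n$-cylinder of $y$, and let $h=0$ elsewhere. Then $\|h\|_\theta\le3\theta^{-n}$ and
$$L^n_{f+iw\psi}h(x)=L_f^n1(x)\ge ce^{nP(f)}.$$
Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\rho\ge\theta e^{P(f)}$.

Next, positivity of the Fejér kernel gives
$$\frac1W\int_{-W}^W\Big(1-\frac{|w|}W\Big)|L^n_{f+iw\psi}1(x)|^2dw\ge\sum_{\sigma^ny=x}e^{2f^n(y)}\ge ce^{nP(2f)}.$$
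Take $W=e^{Dn}$ with a fixed $D>2P(f)-P(2f)$. The range $|w|\le w_0$ then contributes $o(e^{nP(2f)})$. Hence $e^{nP(2f)}\le Ce^{2\varepsilon Dn}(e^\varepsilon\rho)^{2n}$ for large $n$, and so $\rho\ge e^{P(2f)/2}$. ∎

**Lemma 4.** *If $G$ is good and $w\ne0$, then $L_{f+i\phi_{b,w}}$ has spectral radius less than $e^{P(f)}$.*

*Proof.* Otherwise, raise the identity in (F3) to the power $k$. The spectral radius at $(kb,kw)$ would equal $e^{P(f)}$ for every $k$, contradicting (2) with $K=2$. ∎

In particular, no function $g-a'\tau$ is cohomologous to a constant. Hence $\beta''>0$ in both cases of Theorem C. The minimizer $\xi$ exists because $a$ is an interior point.

## 5. Two-sided observables

Let $L_f1=1$, and let $\mu$ be the equilibrium state of $f$ on $\Sigma$. From now on $\theta$ is close enough to $1$ that all the Hölder functions involved lie in $\mathcal F_\theta$ or $\mathcal F_\theta(\Sigma)$. For complex $\Phi\in\mathcal F_\theta$ and $U,V\in\mathcal F_\theta(\Sigma)$, put
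$$I_n=\int Ue^{\Phi^n}\,V\circ\sigma^n\,d\mu,\qquad L=L_{f+\Phi},\qquad\lambda=e^{P(f+\operatorname{Re}\Phi)}.$$

**Lemma 5.** *There are $\bar U\in\mathcal F_\theta$, linear functionals $\ell_k$ and numbers $E_n$ such that*
$$I_n=\sum_{k=0}^n\ell_k(L^{n-k}\bar U)+E_n.\tag{9}$$
*They satisfy*
$$\|\bar U\|_\theta\le C\|U\|_\theta,\qquad|\ell_k(h)|\le C(\theta\lambda)^k\|V\|_\theta\|h\|_\infty,\qquad|E_n|\le C(\theta\lambda)^n\|U\|_\infty\|V\|_\theta,$$
*uniformly for $\operatorname{Re}\Phi$ in bounded sets. They depend holomorphically on $(\Phi,U,V)$.*

*Proof.* Let $\bar U$ be the conditional expectation of $U$ given the future:
$$\bar U(x)=\lim_{j\to\infty}\sum_{\sigma^jy=x}e^{f^j(y)}U(\sigma^j\hat y).$$
If $x,x'$ share their first $k\ge1$ symbols, corresponding weights have ratio $1+O(\theta^k)$. Corresponding values of $U$ differ by $O(\theta^k|U|_\theta)$. This bounds $\|\bar U\|_\theta$.

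As in (F4), write $V=\sum_{k\ge0}V_k$, where $V_k$ depends on the coordinates in $[-k,k]$ and $\|V_k\|_\infty\le C\theta^k\|V\|_\theta$. The function $V_k\circ\sigma^k$ is one-sided. Put
$$\ell_k(h)=\int h\,e^{\Phi^k}\,V_k\circ\sigma^k\,d\mu .$$
Since $L_f^*\mu=\mu$, the term $V_k$ with $k\le n$ contributes $\ell_k(L^{n-k}\bar U)$ to $I_n$. Let $E_n$ collect the terms with $k>n$. The bounds follow from $\int e^{\operatorname{Re}\Phi^k}d\mu\le C\lambda^k$. ∎

We apply this to a flow $\tilde\varphi_t$ on $\Lambda$ coded by $(\Sigma,\pi)$ with a Hölder roof $r$. It will be either $\varphi_t$ or a time change of it. Let $m=\mu\times dt/\bar r$, where $\bar r=\int r\,d\mu$. For Hölder $A_1,A_2,\Psi$ on $\Lambda$, put
$$\Psi^T=\int_0^T\Psi\circ\tilde\varphi_t\,dt,\qquad\psi(x)=\Psi^{r(x)}(\pi x),\qquad Z_T=\int A_1e^{z\Psi^T}A_2\circ\tilde\varphi_T\,dm .$$
Write $Z_T=\sum_nZ_{T,n}$ according to the number $n$ of returns up to time $T$. A point $(x,t)$ reaches $(\sigma^nx,t')$ at time $T=r^n(x)-t+t'$. This substitution shows that, for $n\ge1$,
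$$\int_0^\infty e^{-sT}Z_{T,n}\,dT=I_n.\tag{10}$$
Here $\Phi=z\psi^+-sr^+$ and, with $v=zu_\psi-su_r$,
$$U(x)=\frac{e^{v(x)}}{\bar r}\int_0^{r(x)}e^{st-z\Psi^t(\pi x)}A_1(\tilde\varphi_t\pi x)\,dt,\qquad V(x)=e^{-v(x)}\int_0^{r(x)}e^{-st+z\Psi^t(\pi x)}A_2(\tilde\varphi_t\pi x)\,dt .$$
These functions are entire in $(s,z)$. Their norms are $O(1+|s|+|z|)$ when the real parts are bounded. Summing (9) over $n$ gives, for large $\operatorname{Re}s$,
$$\int_0^\infty e^{-sT}Z_T\,dT=\ell\big((1-L)^{-1}\bar U\big)+E,\qquad\ell=\sum_k\ell_k.\tag{11}$$
Both $\ell$ and $E$ are holomorphic wherever $\theta\lambda<1$.

## 6. Proof of Theorem C

Define
$$\nu_T(\chi)=e^{-\gamma T}\int\chi(W_T)e^{\xi W_T}d\mathbf P,\qquad N_T(w)=\int e^{iwy}\,d\nu_T(y).$$
Then $\nu_T(\chi)=\frac1{2\pi}\int N_T\hat\chi\,dw$. It suffices to find $\delta'>0$ such that
$$\sqrt{2\pi\beta''(\xi)T}\;\nu_T(\chi)\to c_a\tag{12}$$
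uniformly over smooth $\chi\ge0$ with
$$\operatorname{supp}\chi\subset[-2,2],\qquad\int\chi=1,\qquad|\hat\chi(w)|\le C(1+e^{-\delta'T}|w|)^{-12}.\tag{13}$$

Indeed, let $\delta<\delta'$. Enlarge or shrink $I$ by $e^{-\delta'T}$ at each end, mollify its indicator at that scale, and multiply by $e^{-\xi y}$. This gives a majorant and a minorant of $e^{-\xi y}1_I$, each with integral $(1+o(1))\int_Ie^{-\xi y}dy$. After normalization, both satisfy (13).

Each derivative of $\hat\chi$ is bounded uniformly over the class (13).

### 6.1 Discrete time

Put $z=\xi+iw$. Then $e^{\gamma T}N_T(w)=I_T$, with $\Phi=z\psi^+$, $U=e^{zu_\psi}$ and $V=e^{-zu_\psi}$. We consider three ranges of $w$.

For $|w|\le w_1$ with $w_1$ small, analytic perturbation of the leading eigenvalue and (9) give
$$N_T(w)=c(w)e^{T(\beta(z)-\gamma)}+O(e^{-\eta T}),\qquad c(w)=\sum_ke^{-k\beta(z)}\ell_k(\Pi_z\bar U),$$
where $\Pi_z$ is the eigenprojection. The function $c$ is analytic. We have $c(0)=c_a>0$ by (F1), since $u_\psi$ is bounded. As
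$$\beta(z)-\gamma=-\tfrac12\beta''(\xi)w^2+O(|w|^3),$$
Laplace's method gives the main term in (12).

For $w_1\le|w|\le w_0$, Lemma 4, compactness and (9) show that $N_T(w)$ is uniformly exponentially small.

For $|w|\ge w_0$, put $\varrho=\varrho(f+\xi\psi^+)<e^\gamma$. The norms of $U$ and $V$ are $O(|w|)$, so (2) and (9) give
$$|N_T(w)|\le C(T+1)|w|^{2+\varepsilon}(e^{\varepsilon-\gamma}\varrho)^T .$$
By (13), this range contributes $O\big(Te^{(3+\varepsilon)\delta'T}(e^{\varepsilon-\gamma}\varrho)^T\big)$. This proves case (i) for every
$$\delta<\tfrac13\big(\gamma-\log\varrho(f+\xi\psi^+)\big).$$

### 6.2 Continuous time

The flow may mix arbitrarily slowly. We therefore smooth in $T$, at a scale depending on the frequency.

Use §5 with $r=\tau$, $\Psi=G-a$ and $A_1=A_2=1$. Let $f$ be normalized and cohomologous to the return integral of $F-\Pr(F)$. Then $m=\mathbf P$, and
$$P(f-\beta(t)\tau+t\psi^+)=0.\tag{14}$$

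We first note that $N_T(0)\asymp1$. Partition $\Sigma$ into cylinders, of varying lengths $n$, on which $|\tau^n-T|\le C$. On each of them, the Gibbs property makes $e^{\xi\psi^n-\gamma\tau^n}\mu$ comparable to the equilibrium state of $f-\gamma\tau+\xi\psi^+$. Summing over the cylinders proves the claim.

Set $\nu_T=0$ for $T<0$. Fix a strictly positive Schwartz function $\kappa$ with $\int\kappa=1$ and $\operatorname{supp}\hat\kappa\subset[-1,1]$. For $B\ge1$, a superscript $B$ denotes convolution in $T$ with $B\kappa(B\,\cdot)$.

**Step 1: bounded frequencies.** The Laplace transform of $N_T(w)$ is given by (11), with
$$L=L_{f-(\gamma+s)\tau+(\xi+iw)\psi^+}.$$
For $s=ib$ and $(b,w)\ne(0,0)$, the operator $1-L$ is invertible. This follows from Lemma 4 if $w\ne0$, and from weak mixing and (F3) if $w=0$.

Near $(0,0)$, use the leading eigenvalue, (14) and the implicit function theorem. The transform equals $c(w)/(s-s(w))$ plus a holomorphic function, where $c$ is analytic and
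$$s(w)=\beta(\xi+iw)-\gamma=-\tfrac12\beta''(\xi)w^2+O(|w|^3).$$

Fix a small $w_1$. Put $M_T(w)=c(w)e^{Ts(w)}$ for $T\ge0$ and $|w|\le w_1$, and $M_T(w)=0$ otherwise. Fix $B$ and $R$. The Laplace transform of $N_T-M_T$ extends holomorphically across $[-iB,iB]$. It is bounded there, together with its derivative, uniformly for $|w|\le R$. Fourier inversion and one integration by parts give
$$N_T^B(w)-M_T^B(w)=O_{B,R}(1/T)\qquad(|w|\le R).\tag{15}$$
Since $\int|\partial_TM_T|\,dw=O(T^{-3/2})$ and $\kappa$ is Schwartz, it follows that
$$\int_{-R}^R|N_T^B-M_T|\,dw=O_{B,R}(1/T).\tag{16}$$

The function $N_T(0)$ is Lipschitz on $T\ge0$. Taking $w=0$ in (15), and letting $T\to\infty$ and then $B\to\infty$, gives $N_T(0)\to c(0)$. Hence $c(0)=c_a>0$.

**Step 2: the cost of smoothing.** For $T\ge1$ and $|t-T|\le1$ we have $|W_t-W_T|\le C$. By positivity of $\kappa$ and (16) with $B=R=1$,
$$\nu_T([y,y+1])\le C\nu_T^1\big(\kappa(\cdot-y)\big)\le CT^{-1/2}$$
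uniformly in $y$.

For a Schwartz function $\zeta$, put $\|\zeta\|_*=\sup_y(1+y^2)(|\zeta(y)|+|\zeta'(y)|)$. Differentiating the definition of $\nu_T$ gives
$$|\partial_T\nu_T(\zeta)|\le C\nu_T(|\zeta|+|\zeta'|)\le CT^{-1/2}\|\zeta\|_* .$$
Use this for $|t-T|\le T/2$, and the decay of $\kappa$ elsewhere. We obtain
$$|\nu_T(\zeta)-\nu_T^B(\zeta)|\le CB^{-1}T^{-1/2}\|\zeta\|_*\qquad(T\ge2).\tag{17}$$

**Step 3: high frequencies.** Let $\chi$ satisfy (13), and let $R_0$ be a large power of $2$. A smooth dyadic partition of frequencies gives
$$\chi=\chi_0+\sum_{R>R_0}\chi_R .$$
Here $\hat\chi_0=\hat\chi$ on $[-R_0,R_0]$, $\hat\chi_0$ is supported in $[-2R_0,2R_0]$, and $\hat\chi_R$ is supported in $R/2\le|w|\le2R$. Since the derivatives of $\hat\chi$ are bounded, $\|\chi_0\|_*\le CR_0^2$ and $\|\chi_R\|_*\le CR^2$.

For $\chi_R$, take $B=R^3$. By (17), replacing $\nu_T$ by $\nu_T^B$ costs $O(R^{-1}T^{-1/2})$. Split $N_T^B(w)$ according to the number $n$ of returns, and put $c_1=1/(4\tau_+)$.

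For large $T$, the terms with $n\le c_1T$ come from times at most $T/2$. By the decay of $\kappa$, their total is $O(1/(BT))$.

By (10), a term with $n>c_1T$ equals
$$\frac1{2\pi}\int_{-B}^Be^{ibT}I_n\,\hat\kappa(b/B)\,db,$$
where $I_n$ is evaluated at $s=\gamma+ib$ and $z=\xi+iw$. The phase is $\phi_{b+aw,w}$, with $|b+aw|\le|w|^4$, and $\lambda=1$. The norms of $U$ and $V$ are $O(R^3)$. So (2) and (9) give $|I_n|\le CR^7\rho^n$ for a fixed $\rho<1$.

Integrating in $b$ and $w$, we get
$$|\nu_T(\chi_R)|\le CR^{-1}T^{-1/2}+CR^{11}\rho^{c_1T}(1+e^{-\delta'T}R)^{-12}.$$
The sum over dyadic $R>R_0$ is $O(R_0^{-1}T^{-1/2}+e^{11\delta'T}\rho^{c_1T})$. Choose $\delta'$ with $11\delta'<c_1\log(1/\rho)$.

**Step 4: conclusion.** For $\chi_0$, take $B=R_0^3$. Then (16), (17) and Laplace's method give
$$\nu_T(\chi_0)=\frac{c_a+o(1)}{\sqrt{2\pi\beta''(\xi)T}}+O(R_0^{-1}T^{-1/2})+O_{R_0}(1/T).$$
Letting $T\to\infty$ and then $R_0\to\infty$ proves (12). ∎

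## 7. Proof of Theorem D

We follow the usual Laplace transform argument [D1]. The flow of $X/G$ has roof $r=g$, and its equilibrium states have the form used in §5. Take $z=0$, so that $Z_T$ is the correlation of two $\alpha$-Hölder functions $A_1,A_2$. In (11) we have $L=L_{f-sg^+}$.

Apply Theorem A(b) with $b=0$ and $w=-\operatorname{Im}s$. It shows that (11) is holomorphic and $O(|s|^3)$ for $|\operatorname{Re}s|\le\eta$ and large $|\operatorname{Im}s|$. By Lemma 4 and (F3), after decreasing $\eta$, the only possible singularity in $\operatorname{Re}s\ge-\eta$ is a simple pole at $0$. By ergodicity, its residue is $\int A_1\,dm\int A_2\,dm$.

Convolve $Z_T$ with a $C_c^\infty$ mollifier of width $\epsilon$. This changes $Z_T$ by $O(\epsilon^\alpha)$, and multiplies its transform by a factor that is $O((1+\epsilon|s|)^{-5})$. Shifting the inversion contour to $\operatorname{Re}s=-\eta$ gives
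$$Z_T=\int A_1\,dm\int A_2\,dm+O(\epsilon^\alpha+\epsilon^{-4}e^{-\eta T}).$$
Take $\epsilon=e^{-\eta T/5}$.

A time change preserves Axiom A and the basic sets. There are finitely many basic sets, and a finite intersection of prevalent sets is dense [HSY]. So we can choose $G$ arbitrarily $C^\infty$-close to $1$ and good on every nontrivial basic set. ∎

## 8. Exceptional observables exist

Take the geodesic flow of a Schottky surface having two closed geodesics with irrational length ratio. It satisfies the geometric assumptions of [PS2] (see [S]). Its Markov rectangles can be chosen to be disjoint Cantor sets, so that the coding is one-to-one.

Let $\psi$ be a small function of the first $k$ symbols. Let $\zeta\in C_c^\infty(0,\min\tau)$ have integral $1$, and define
$$G(\varphi_t\pi x)=1+\psi(x)\zeta(t),\qquad0\le t\le\tau(x).$$
Then $G$ is positive, Hölder and constant on the stable leaves of the flow boxes, and $g=\tau+\psi$.

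Choose three closed orbits with lengths $l=(l_1,l_2,l_3)$, where $l_1/l_2\notin\mathbb Q$. For large $k$, their $\psi$-sums $p=(p_1,p_2,p_3)$ can be varied independently. Require $p_1>0>p_2$, so that $a=1$ is an interior point. For almost every such $\psi$, two further properties hold.

1. The vectors $l$ and $p$ are independent, and their span contains no nonzero integer vector. So no nontrivial combination $t_0+t_1G$ has all its periods in $\mathbb Z$. This gives the flow independence assumed in [PS2].
2. We have $|\psi^n(x)|\ge cn^{-C}$ for all $n$ and $x$. This follows from Borel–Cantelli, because $\psi^n(x)$ is one of polynomially many nonzero integer combinations of the values of $\psi$.

For every $\delta>0$, the set $\{|g^n-\tau^n|<e^{-\delta n}\}$ is therefore empty for large $n$. Also, by Dirichlet's theorem, $e^{i\phi_{w,w}}=e^{iw\psi}$ tends to $1$ along a sequence $w\to\infty$. So (1) fails on the ray $b=w$.

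Thus Theorems A(b) and C cannot hold for every $G$, even under all the hypotheses of [PS2].
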